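\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\D}{\mathrm{D}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Derived invariance of uniruledness]{Derived invariance of uniruledness and of the\\ nonvanishing, abundance and minimal model conjectures}
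\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the canonical classes of two derived equivalent smooth projective varieties become $\bbQ$-linearly equivalent on a common generically finite cover. This holds in every dimension and characteristic. Over $\bbC$, we deduce that uniruledness and the numerical Kodaira dimension are derived invariants, and that so is the validity of the nonvanishing, abundance and minimal model conjectures. The same argument settles Uehara's conjecture on the Fourier--Mukai support dimension. As an application, every fourfold with a non-birational Fourier--Mukai partner is uniruled or has a good minimal model.
\end{abstract}

\maketitle

\section{Introduction and statement of results}
Let $k$ be an algebraically closed field. For a smooth projective $k$-variety $X$, we denote by $K_X$ its canonical class and by $\D(X)$ its bounded derived category of coherent sheaves. When $k=\bbC$, we denote by $\kappa(X)$ the Kodaira dimension of $X$ and by $\kappa_\sigma(D)$ the numerical dimension of a divisor $D$ in the sense of Nakayama \cite{Nakayama}, with $\kappa_\sigma(D)=-\infty$ if $D$ is not pseudo-effective. A {\em minimal model} of $X$ is a projective $\bbQ$-factorial terminal variety, birational to $X$, whose canonical class is nef. It is called {\em good} if this class is semiample. The minimal model program makes the following four predictions about a smooth projective complex variety $X$:

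\vspace{0.2cm}

Conjecture $NV(X)$ (nonvanishing): {\it Either $X$ is uniruled or $\kappa(X)\geq 0$}.

\vspace{0.2cm}

Conjecture $A(X)$ (abundance): {\it We have $\kappa(X)=\kappa_\sigma(K_X)$}.

\vspace{0.2cm}

Conjecture $M(X)$: {\it Either $X$ is uniruled or $X$ has a minimal model}.

\vspace{0.2cm}

Conjecture $G(X)$: {\it Either $X$ is uniruled or $X$ has a good minimal model}.

\vspace{0.2cm}

The last one implies the other three. In dimension $\leq 3$ they are classical theorems; see \cite{KMM,KM} and the references therein.

Two smooth projective $k$-varieties $X$ and $Y$ are {\em derived equivalent}, or {\em Fourier--Mukai partners}, if there is a $k$-linear exact equivalence $\D(X)\simeq \D(Y)$. A basic problem is to decide how much of the birational classification such an equivalence preserves. Orlov \cite{Orlov-survey} showed that $X$ and $Y$ have isomorphic canonical rings, so that $\kappa(X)=\kappa(Y)$. Kawamata \cite{Kawamata} showed that $K_X$ is nef if and only if $K_Y$ is nef, in which case their numerical dimensions agree. He also showed that if $X$ is of general type, then $X$ and $Y$ are {\em $K$-equivalent}: their canonical classes agree on a common birational model. In general, partners need not be birational, and birational partners need not be $K$-equivalent \cite{Uehara-example}. Our first result is a form of Kawamata's theorem which needs no hypothesis.

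\begin{theorem}\label{thm:cover}
Let $X$ and $Y$ be derived equivalent smooth projective $k$-varieties. There exist a normal projective $k$-variety $W$ and generically finite surjective morphisms $p\colon W\to X$ and $q\colon W\to Y$ such that $p^\ast K_X\sim_\bbQ q^\ast K_Y$.
\end{theorem}

Kawamata compares $K_X$ and $K_Y$ on the irreducible components of the support of the Fourier--Mukai kernel. One of these components dominates $X$ and one dominates $Y$. This is enough for nefness, which can be tested on arbitrary curves. For pseudo-effectivity one needs a single component dominating both varieties. We show that such a component exists once the given equivalence is composed with a suitable autoequivalence.

\begin{theorem}[Uniruledness]\label{thm:uniruled}
Let $X$ and $Y$ be as in Theorem \ref{thm:cover}.
\begin{itemize}
\item[(i)] The class $K_X$, resp. $-K_X$, is pseudo-effective if and only if $K_Y$, resp. $-K_Y$, is pseudo-effective.
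\item[(ii)] If $k=\bbC$, then $X$ is uniruled if and only if $Y$ is uniruled.
\item[(iii)] If $k=\bbC$, then $\kappa_\sigma(K_X)=\kappa_\sigma(K_Y)$ and $\kappa_\sigma(-K_X)=\kappa_\sigma(-K_Y)$.
\end{itemize}
\end{theorem}

\begin{theorem}[Derived invariance]\label{thm:main}
For derived equivalent smooth projective complex varieties $X$ and $Y$, the following equivalences hold:
$$NV(X)\Leftrightarrow NV(Y)\quad\; A(X)\Leftrightarrow A(Y)\quad\; M(X)\Leftrightarrow M(Y)\quad\; G(X)\Leftrightarrow G(Y)\,.$$
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] If one grants abundance for both $X$ and $Y$, then the assertions of Theorem \ref{thm:uniruled} about $K_X$ over $\bbC$ reduce to Orlov's equality $\kappa(X)=\kappa(Y)$. Our proof uses no case of abundance. It also applies to $-K_X$, for which no such reduction is available, and to positive characteristic.
\item[(ii)] Toda \cite{Toda} and Lieblich--Olsson \cite{LO} compare partners through pluricanonical sections, and Caucci--Lombardi \cite{CL} through irregular fibrations. Here $X$ need not have any pluricanonical section or any $1$-form.
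\item[(iii)] Our method does not decide whether rational connectedness is a derived invariant.
\end{itemize}
\end{remark}

\subsection*{Uehara's conjecture}
Let $X$ be a smooth projective variety of dimension $n$. Consider the kernels of all the autoequivalences of $\D(X)$, and those irreducible components of their supports which dominate the first factor of $X\times X$. Uehara \cite{Uehara} calls the largest dimension of such a component the {\em Fourier--Mukai support dimension} $N_X$; thus $n\leq N_X\leq 2n$. He says that $X$ is {\em of $K$-equivalent type} if $N_X=n$. Likewise, an equivalence $\D(X)\to\D(Y)$ is {\em of $K$-equivalent type} if the support of its kernel has an $n$-dimensional component dominating $X$. Over $\bbC$, this last condition implies that $X$ and $Y$ are $K$-equivalent; see \cite{Kawamata,Uehara}. Uehara proved that $N_X$ is a derived invariant of surfaces and formulated a conjecture for all dimensions \cite[Conj.~5.5]{Uehara}. We prove it:

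\begin{theorem}\label{thm:Uehara}
Let $X$ and $Y$ be as in Theorem \ref{thm:cover}.
\begin{itemize}
\item[(i)] We have $N_X=N_Y$.
\item[(ii)] If $X$ is of $K$-equivalent type, then so is every equivalence $\D(X)\to \D(Y)$.
\end{itemize}
\end{theorem}

\subsection*{Varieties with large Fourier--Mukai kernels}
An equivalence which spreads out the points of $X$ far enough already forces the four conjectures to hold.

\begin{theorem}\label{thm:large}
Let $\Phi\colon \D(X)\to\D(Y)$ be an equivalence between smooth projective complex varieties of dimension $n$. Assume that $\dim \Supp \Phi(\cO_x)\geq n-3$ for a general point $x\in X$. Then $G(X)$ and $G(Y)$ hold.
\end{theorem}

If $\Phi(\cO_x)$ has finite support for general $x$, then $\Phi$ is of $K$-equivalent type. Taking $n=4$, we therefore obtain:

\begin{corollary}
Let $X$ be a smooth projective complex fourfold having a Fourier--Mukai partner which is not $K$-equivalent to $X$ (for instance, one which is not birational to $X$). Then $X$ is uniruled or has a good minimal model.
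\end{corollary}

\section{Preliminaries}
Varieties are irreducible, and equivalences are $k$-linear and exact. All the statements above are trivial in dimension zero, so we assume $\dim X\geq 1$.

\subsection{Generic points and correspondences}
Fix an algebraically closed field $\Omega\supset k$ of infinite transcendence degree over $k$. Given $\Omega$-points $a$ and $b$ of $k$-varieties, we write $k(a)$ and $k(a,b)$ for the subfields of $\Omega$ that they generate. We write $\td(a)$, $\td(a,b)$ and $\td(b/a)$ for the transcendence degrees of $k(a)/k$, $k(a,b)/k$ and $k(a,b)/k(a)$. A point $a\in X(\Omega)$ is {\em generic} if $\td(a)=\dim X$. The group $\Aut(\Omega/k)$ acts transitively on the generic points of $X(\Omega)$.

Let $X$, $Y$ and $T$ be projective $k$-varieties, and let $Z\subset X\times Y$ and $Z'\subset Y\times T$ be closed subsets. We denote by $Z^t\subset Y\times X$ the transpose of $Z$, and by $Z'\circ Z\subset X\times T$ the image of $Z\times_Y Z'$. For $a\in X(\Omega)$, let $Z[a]\subset Y_\Omega$ be the fibre of $Z$ over $a$. It is a closed subset defined over $k(a)$. When it is nonempty, we have
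\begin{equation}\label{eq:trdeg}
\dim Z[a]=\max\{\td(b/a)\mid b\in Z[a]\}\,.
\end{equation}
If $Z\to X$ is surjective, then the semicontinuity of the fibre dimension gives
\begin{equation}\label{eq:semicontinuity}
\dim Z[a']\geq \dim Z[a]\quad\text{for $a$ generic and $a'\in X(\Omega)$ arbitrary}\,.
\end{equation}

\subsection{Supports of Fourier--Mukai kernels}
By Orlov's theorem \cite{Orlov}, an equivalence $\Phi\colon \D(X)\to\D(Y)$ is the integral functor of a kernel $\cP\in\D(X\times Y)$, which is unique up to isomorphism. We set $Z(\Phi):=\Supp\cP$ and call it the {\em support} of $\Phi$. The next lemma is well known; see \cite[\S5.1 and \S6.2]{Huybrechts}. The argument for (iii) is due to Kawamata \cite{Kawamata}.

\begin{lemma}\label{lem:basic}
Let $\Phi\colon \D(X)\to\D(Y)$ be an equivalence.
\begin{itemize}
\item[(i)] We have $\dim X=\dim Y$ and $Z(\Phi^{-1})=Z(\Phi)^t$.
\item[(ii)] The projections from $Z(\Phi)$ to $X$ and to $Y$ are surjective.
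\item[(iii)] Let $W$ be a normal variety over $k$ or over $\Omega$, and $(p,q)\colon W\to X\times Y$ a $k$-morphism with image in $Z(\Phi)$. Then $p^\ast K_X\sim_\bbQ q^\ast K_Y$.
\end{itemize}
\end{lemma}
\begin{proof}
The two adjoints of $\Phi$ have kernels $\cP^\vee\otimes\omega_X[\dim X]$ and $\cP^\vee\otimes\omega_Y[\dim Y]$. Both adjoints are inverse to $\Phi$, so these kernels are isomorphic. This proves (i) and shows that $\cP\simeq\cP\otimes\cM$, where $\cM:=\omega_X\boxtimes\omega_Y^{-1}$. The fibre of $Z(\Phi)$ over a closed point $x$ is the support of the nonzero object $\Phi(\cO_x)$. Together with (i), this proves (ii).

In (iii), the derived pull-back of the perfect complex $\cP$ has support $W$. Hence one of its cohomology sheaves $\cF$ has rank $r>0$, and $\cF\simeq\cF\otimes (p,q)^\ast\cM$. Taking determinants, we find that $(p,q)^\ast\cM^{\otimes r}$ is trivial on the smooth locus of $W$. Since $W$ is normal, it is trivial on $W$.
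\end{proof}

The support of a composite of equivalences may be much smaller than the composite of the supports, as $\Phi^{-1}\circ\Phi$ shows. Inserting an ample line bundle prevents this cancellation.

\begin{lemma}\label{lem:composition}
Let $\Phi\colon\D(X)\to\D(Y)$ and $\Psi\colon\D(Y)\to\D(T)$ be equivalences and $\cL$ an ample line bundle on $Y$. For $m\gg0$, we have
$$Z\big(\Psi\circ(-\otimes\cL^{m})\circ\Phi\big)=Z(\Psi)\circ Z(\Phi)\,.$$
\end{lemma}
\begin{proof}
Let $\cE$ be the derived tensor product of the pull-backs to $X\times Y\times T$ of the kernels of $\Phi$ and $\Psi$. Its support is $Z(\Phi)\times_Y Z(\Psi)$. The composite has kernel $R\pi_\ast(\cE\otimes\cL^m)$, where $\pi$ is the projection onto $X\times T$. The pull-back of $\cL$ is $\pi$-ample. Hence, for $m\gg0$, each of the finitely many sheaves $\cH^i(\cE)\otimes\cL^m$ is $\pi$-generated and has no higher direct images. The $i$-th cohomology sheaf of the kernel is then $\pi_\ast(\cH^i(\cE)\otimes\cL^m)$, and its support is exactly $\pi(\Supp\cH^i(\cE))$. It remains to take the union over $i$.
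\end{proof}

\subsection{Nakayama--Zariski decompositions}\label{sub:Zariski}
Here $k=\bbC$. Let $D$ be a pseudo-effective $\bbR$-divisor on a smooth projective variety $V$, and $H$ an ample divisor. For a prime divisor $E\subset V$, one sets
$$\sigma_E(D):=\lim_{\varepsilon\to0^+}\inf\{\mult_E\Delta\mid 0\leq\Delta\equiv D+\varepsilon H\}\,.$$
One then sets $N_\sigma(D):=\sum_E\sigma_E(D)E$ and $P_\sigma(D):=D-N_\sigma(D)$. We use the following facts from \cite[Chap.~III, \S1 and \S5]{Nakayama}.
\begin{itemize}
\item[(N1)] The function $\sigma_E$ is lower semicontinuous on the pseudo-effective cone.
\item[(N2)] If $D=P+N$ with $P$ nef and $N\geq0$, then $N_\sigma(D)\leq N$.
\item[(N3)] If $P_\sigma(D)$ is nef and $h\colon V'\to V$ is a surjective morphism of smooth projective varieties, then $P_\sigma(h^\ast D)=h^\ast P_\sigma(D)$.
\item[(N4)] Let $\nu\colon V\to V_0$ be a birational morphism onto a normal projective variety, $D_0$ a pseudo-effective $\bbQ$-Cartier $\bbQ$-divisor on $V_0$, and $F\geq0$ a $\nu$-exceptional divisor. Then $P_\sigma(\nu^\ast D_0+F)=P_\sigma(\nu^\ast D_0)$.
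\end{itemize}
We also use the following case of a theorem of Birkar and Hu \cite[Thm.~1.1]{BH}. Suppose that $K_X$ is pseudo-effective and that $P_\sigma(\rho^\ast K_X)$ is nef for some birational morphism $\rho\colon X'\to X$ of smooth projective varieties. Then $X$ has a minimal model.

\section{Chains of supports}\label{sec:chains}
In this section we join points by chains of supports of kernels. This is modelled on the way Campana \cite{Campana} and Koll\'ar \cite[\S IV.4]{Kollar} join points by chains of cycles.

Given a smooth projective $k$-variety $X$, let $\cR(X)$ be the set of those supports of autoequivalences of $\D(X)$ which contain the diagonal. By Lemmas \ref{lem:basic} and \ref{lem:composition}, this set is stable under transposition and composition. The same lemmas show that
\begin{equation}\label{eq:ZZ}
Z^t\circ Z\in\cR(X)\quad\text{and}\quad Z\circ Z^t\in\cR(Y)
\end{equation}
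whenever $Z$ is the support of an equivalence $\D(X)\to\D(Y)$.

For $a,b\in X(\Omega)$, write $a\sim b$ if $b\in R[a]$ for some $R\in\cR(X)$. This is an equivalence relation. Set
$$d(a):=\max\{\dim R[a]\mid R\in\cR(X)\}\,.$$
If $b\in S[a]$ with $S\in\cR(X)$, then $R[b]\subset(R\circ S)[a]$ for every $R$. Hence $d(a)$ depends only on the equivalence class of $a$. We define
$$e(X):=d(a)\quad\text{for a generic point }a\in X(\Omega)\,.$$
By \eqref{eq:semicontinuity}, we have $d(a')\geq e(X)$ for every $a'\in X(\Omega)$.

\begin{lemma}\label{lem:transport}
Let $Z$ be the support of an equivalence $\D(X)\to\D(Y)$, and let $a\in X(\Omega)$ be generic. Then
$$\max\{\dim(R\circ Z)[a]\mid R\in\cR(Y)\}=e(Y)\,.$$
In particular, $\dim Z[a]\leq e(Y)$.
\end{lemma}
\begin{proof}
For an arbitrary point $(x,y)\in Z(\Omega)$ and every $R\in\cR(Y)$, we have
$$R[y]\subset(R\circ Z)[x]\subset(R\circ Z\circ Z^t)[y]\,.$$
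In view of \eqref{eq:ZZ}, this gives
\begin{equation}\label{eq:d}
d(y)=\max\{\dim(R\circ Z)[x]\mid R\in\cR(Y)\}\,.
\end{equation}
Let $b'\in Y(\Omega)$ be generic. By Lemma \ref{lem:basic}(ii), we can choose $a'\in Z^t[b']$ and $b\in Z[a]$. Applying \eqref{eq:d} to $(a',b')$ and to $(a,b)$, and using \eqref{eq:semicontinuity}, we get
$$e(Y)=d(b')=\max_R\dim(R\circ Z)[a']\geq\max_R\dim(R\circ Z)[a]=d(b)\geq e(Y)\,.$$
Thus equality holds throughout.
\end{proof}

\begin{proposition}\label{prop:key}
Let $X$ and $Y$ be derived equivalent, of dimension $n$. Then $e(X)=e(Y)$. Moreover, there is an equivalence $\D(X)\to\D(Y)$ whose support contains a closed subvariety of dimension $n+e(X)$ which dominates both $X$ and $Y$.
\end{proposition}
\begin{proof}
By symmetry, we may assume that $e(X)\leq e(Y)$. Let $Z_0$ be the support of any equivalence $\D(X)\to\D(Y)$, and let $a\in X(\Omega)$ be generic. Lemma \ref{lem:transport} provides $R\in\cR(Y)$ such that $Z:=R\circ Z_0$ satisfies $\dim Z[a]=e(Y)$. By Lemma \ref{lem:composition}, $Z$ is again the support of an equivalence.

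Using \eqref{eq:trdeg}, choose $b\in Z[a]$ with $\td(b/a)=e(Y)$. Since $Z^t[b]\subset(Z^t\circ Z)[a]$, it follows from \eqref{eq:trdeg} and \eqref{eq:ZZ} that
$$\td(a/b)\leq\dim Z^t[b]\leq d(a)=e(X)\,.$$
Computing $\td(a,b)$ in two ways, we obtain
$$n+e(Y)=\td(a,b)=\td(b)+\td(a/b)\leq n+e(X)\leq n+e(Y)\,.$$
Therefore $e(X)=e(Y)$ and $\td(b)=n$, so $b$ is a generic point of $Y$. The closure in $X\times Y$ of the image of $(a,b)$ is the required subvariety.
\end{proof}

\section{Proof of Theorems \ref{thm:cover} and \ref{thm:uniruled}}
Set $e:=e(X)$ and let $V\subset X\times Y$ be the subvariety given by Proposition \ref{prop:key}. Every fibre of $V\to X$ and of $V\to Y$ is projective of dimension $\geq e$. Let $V'$ be the intersection of $V$ with $e$ general very ample divisors. By Bertini's theorem, $V'$ is irreducible of dimension $n$. It meets every one of these fibres, so it surjects onto $X$ and onto $Y$. Let $W$ be the normalization of $V'_{\mathrm{red}}$. The projections $p\colon W\to X$ and $q\colon W\to Y$ are surjective and generically finite, and Lemma \ref{lem:basic}(iii) gives $p^\ast K_X\sim_\bbQ q^\ast K_Y$. This proves Theorem \ref{thm:cover}.

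We turn to Theorem \ref{thm:uniruled}. A divisor $D$ on $X$ is pseudo-effective if and only if $p^\ast D$ is. One implication is clear. For the other, suppose that $p^\ast D$ is pseudo-effective and let $H$ be ample on $X$. As $p^\ast H$ is big, $p^\ast(D+\varepsilon H)$ is big for every rational $\varepsilon>0$. It is therefore $\bbQ$-linearly equivalent to an effective divisor, and so is its push-forward $\deg(p)(D+\varepsilon H)$. Hence $D$ is pseudo-effective. The same applies to $q$, and (i) follows from Theorem \ref{thm:cover}.

By the theorem of Boucksom--Demailly--P\u{a}un--Peternell \cite{BDPP}, a smooth projective complex variety is uniruled if and only if its canonical class is not pseudo-effective. Thus (i) implies (ii). For (iii), replace $W$ by a resolution of singularities. The invariant $\kappa_\sigma$ depends only on the numerical class of a divisor, and it is unchanged by pull-back along surjective morphisms of smooth projective varieties \cite[Prop.~V.2.7]{Nakayama}. Hence
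$$\kappa_\sigma(\pm K_X)=\kappa_\sigma(\pm p^\ast K_X)=\kappa_\sigma(\pm q^\ast K_Y)=\kappa_\sigma(\pm K_Y)\,.$$

\section{Proof of Theorem \ref{thm:main}}
Since $\kappa(X)=\kappa(Y)$, the equivalences $NV(X)\Leftrightarrow NV(Y)$ and $A(X)\Leftrightarrow A(Y)$ follow from Theorem \ref{thm:uniruled}. For the other two, Theorem \ref{thm:uniruled} allows us to assume that $K_X$ and $K_Y$ are both pseudo-effective. We first show that minimal models can be detected on generically finite covers. In this section, a {\em cover} of $X$ is a generically finite surjective morphism onto $X$ from a smooth projective variety.

\begin{proposition}\label{prop:descent}
Let $X$ be a smooth projective complex variety with $K_X$ pseudo-effective. Then $X$ has a minimal model, resp. a good minimal model, if and only if there is a cover $p\colon W\to X$ such that $P_\sigma(p^\ast K_X)$ is nef, resp. a semiample $\bbQ$-divisor.
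\end{proposition}
\begin{proof}
Suppose that $X_0$ is a minimal model of $X$. Choose a smooth projective variety $X_1$ with birational morphisms $\mu\colon X_1\to X$ and $\nu\colon X_1\to X_0$. Write $K_{X_1}=\mu^\ast K_X+E_1=\nu^\ast K_{X_0}+E_2$, where $E_1\geq0$ is $\mu$-exceptional and $E_2\geq0$ is $\nu$-exceptional. Since $K_{X_0}$ is nef, the negativity lemma \cite[Lem.~3.39]{KM} gives $E_2-E_1\geq0$. This divisor is $\nu$-exceptional, so (N2) and (N4) yield
\begin{equation}\label{eq:positive}
P_\sigma(\mu^\ast K_X)=\nu^\ast K_{X_0}\,.
\end{equation}
This proves both ``only if'' assertions.

Conversely, set $D:=p^\ast K_X$ and suppose that $P_\sigma(D)$ is nef. By (N3), we may replace $W$ by any cover of $W$. Passing to a Galois closure and to an equivariant resolution, we may thus assume that a finite group $G$ acts on $W$ over $X$ and that $W/G\to X$ is birational. The divisor $N:=N_\sigma(D)$ is $G$-invariant, because $D$ is. It is therefore the pull-back of an effective $\bbR$-divisor $N_0$ on the $\bbQ$-factorial variety $W/G$.

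Let $X'\to W/G$ be a projective resolution, $\rho\colon X'\to X$ the induced birational morphism, and $N'$ the pull-back of $N_0$ to $X'$. Choose a smooth projective variety $W'$ with a birational morphism $\beta\colon W'\to W$ and a morphism $\pi\colon W'\to X'$, compatible with the maps to $W/G$. By (N3), we have
$$\pi^\ast N'=\beta^\ast N=N_\sigma(\beta^\ast D)\qquad\text{and}\qquad \pi^\ast(\rho^\ast K_X-N')=\beta^\ast P_\sigma(D)\,.$$
The second equality shows that $\rho^\ast K_X-N'$ is nef. Hence $N_\sigma(\rho^\ast K_X)\leq N'$ by (N2).

We claim that equality holds. Let $E\subset X'$ be a prime divisor, $E'\subset W'$ a prime divisor mapping onto $E$, and $r$ the ramification index of $\pi$ along $E'$. Let $H$ be ample on $X'$. Every effective $\Delta\equiv\rho^\ast K_X+\varepsilon H$ satisfies
$$r\mult_E\Delta=\mult_{E'}\pi^\ast\Delta\geq\sigma_{E'}(\beta^\ast D+\varepsilon\pi^\ast H)\,.$$
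Take the infimum over $\Delta$ and let $\varepsilon\to0$. By (N1), we obtain
$$r\,\sigma_E(\rho^\ast K_X)\geq\sigma_{E'}(\beta^\ast D)=\mult_{E'}\pi^\ast N'=r\mult_EN'\,.$$
This proves the claim. Thus $P_\sigma(\rho^\ast K_X)$ is nef, and $X$ has a minimal model $X_0$ by the theorem of Birkar and Hu recalled in \S\ref{sub:Zariski}.

Suppose finally that $P_\sigma(D)$ is a semiample $\bbQ$-divisor. By (N3), we may assume that $p$ factors through the variety $X_1$ of the first paragraph. By \eqref{eq:positive} and (N3), the divisor $P_\sigma(D)$ is then the pull-back of $K_{X_0}$. Semiampleness descends along surjective morphisms of normal projective varieties \cite[Thm.~1.20]{Fujita}. Hence $X_0$ is good.
\end{proof}

Now suppose that $X$ has a minimal model, resp. a good minimal model, and let $W_1\to X$ be a cover as in Proposition \ref{prop:descent}. Let $W$ be as in Theorem \ref{thm:cover}. Let $W_2$ be a projective resolution of a component of $W\times_XW_1$ which dominates $X$. It is a cover of $W_1$, and it comes with covers $p_2\colon W_2\to X$ and $q_2\colon W_2\to Y$ such that $p_2^\ast K_X\sim_\bbQ q_2^\ast K_Y$. These two divisors have the same $N_\sigma$, so
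$$P_\sigma(q_2^\ast K_Y)\sim_\bbQ P_\sigma(p_2^\ast K_X)\,.$$
By (N3), the right-hand side is nef, resp. a semiample $\bbQ$-divisor. Proposition \ref{prop:descent} shows that $Y$ has a minimal model, resp. a good minimal model. Exchanging $X$ and $Y$ completes the proof.

\section{Proof of Theorem \ref{thm:Uehara}}
Let $Z$ be the support of an equivalence $\D(X)\to\D(Y)$, and let $a\in X(\Omega)$ be generic. The largest dimension of a component of $Z$ dominating $X$ is $n+\dim Z[a]$. By Lemma \ref{lem:transport} and Proposition \ref{prop:key}, we have
\begin{equation}\label{eq:bound}
\dim Z[a]\leq e(Y)=e(X)\,.
\end{equation}
When $Y=X$, the bound is attained by some $Z\in\cR(X)$, by the definition of $e(X)$. Hence
$$N_X=n+e(X)\,,$$
and (i) follows from Proposition \ref{prop:key}. If $N_X=n$, then \eqref{eq:bound} shows that every component of $Z$ dominating $X$ has dimension $n$. Such a component exists by Lemma \ref{lem:basic}(ii). This proves (ii).

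\section{Proof of Theorem \ref{thm:large}}
In this section $k=\bbC$. We first show that the generic classes of the relation $\sim$ of \S\ref{sec:chains} give rise to a fibration.

\begin{lemma}\label{lem:fibration}
There exist a smooth projective variety $X'$, birational to $X$, and a surjective morphism with connected fibres from $X'$ onto a smooth projective variety of dimension $n-e(X)$, whose general fibre has torsion canonical class.
\end{lemma}
\begin{proof}
Set $e:=e(X)$ and fix a generic point $a\in X(\Omega)$. Call {\em leaf of $a$} any closed subvariety of $X_\Omega$ of dimension $e$ which is contained in $R[a]$ for some $R\in\cR(X)$. Leaves exist by the definition of $e$, and equivalent generic points have the same leaves. A leaf of $a$ is an irreducible component of some $R[a]$, so it is defined over the algebraic closure $F$ of $k(a)$ in $\Omega$.

Let $C$ be a leaf of $a$, and let $c\in C$ be generic over $F$. Then $\td(a,c)=n+e$, while $\td(a/c)\leq d(c)=d(a)=e$. Hence $c$ is a generic point of $X$. Since all the leaves of $a$ are defined over $F$, the point $c$ lies on no leaf other than $C$. Now $\Aut(\Omega/k)$ acts transitively on the generic points and preserves every $R\in\cR(X)$. It follows that $a$ also lies on exactly one of its leaves, say $C_a$, and that every leaf of $a$ is conjugate to $C_a$. In particular, all the leaves of $a$ have the same Hilbert polynomial with respect to an ample line bundle on $X$.

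Let $B$ be the closure of the point defined by $C_a$ in the Hilbert scheme of $X$ over $k$, with its reduced structure. Every leaf of $a$ defines a point of $B(\Omega)$. Let $\Gamma\subset B\times X$ be the universal family. It is flat over $B$ with geometrically integral generic fibre, so it is integral. The projection $u\colon\Gamma\to X$ is surjective, because $a\in C_a$. Choose $S\in\cR(X)$ with $C_a\subset S[a]$, and set $R:=S\circ S^t$, so that $C_a\times C_a\subset R_\Omega$. By flatness, every component of $\Gamma\times_B\Gamma$ dominates $B$. Therefore $\Gamma_t\times\Gamma_t\subset R_\Omega$, as sets, for every $t\in B(\Omega)$.

Let $b\in C_a$, and let $t\in B(\Omega)$ be such that $b\in\Gamma_t$. Then $\Gamma_t\subset R[b]$. As $b\sim a$, an $e$-dimensional component of $\Gamma_t$ is a leaf of $a$. It has the same Hilbert polynomial as $\Gamma_t$, so it is equal to $\Gamma_t$. Thus the $\Omega$-points of $u^{-1}(b)$ correspond to the leaves of $a$ passing through $b$. These are components of $R[b]$, so there are finitely many of them. For $b=a$ there is exactly one, so $u$ is birational. By Zariski's main theorem, $u$ is then an isomorphism over a neighbourhood of the image of $C_a$ in $X$.

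Consequently, $\Gamma$ is smooth near the generic fibre of $\Gamma\to B$. By generic smoothness and adjunction, $C_a$ is smooth with canonical class $K_X|_{C_a}$. This class is torsion, by Lemma \ref{lem:basic}(iii) applied to $\{a\}\times C_a\subset S_\Omega$. It remains to resolve $B$ and $\Gamma$ without changing the generic fibre.
\end{proof}

The hypothesis of Theorem \ref{thm:large} and \eqref{eq:bound} give $e(X)\geq n-3$. Lemma \ref{lem:fibration} therefore provides a fibration $X'\to B$ with $\dim B\leq3$. What follows is the standard reduction to the base of such a fibration; compare Gongyo--Lehmann \cite{GL}. We may assume that $X$ is not uniruled, so that $K_{X'}$ is pseudo-effective.

A general fibre of $X'\to B$ is its own good minimal model. By a theorem of Hacon and Xu \cite[Thm.~2.12]{HX}, this implies that $X'$ has a good minimal model $X''$ over $B$. We thus obtain a morphism with connected fibres $h\colon X''\to B''$ onto a normal projective variety birational to $B$, such that $K_{X''}$ is $\bbQ$-linearly equivalent to a pull-back from $B''$. In this situation, Ambro's canonical bundle formula \cite[Thm.~0.2]{Ambro} provides a klt pair $(B'',\Delta)$ with
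$$K_{X''}\sim_\bbQ h^\ast(K_{B''}+\Delta)\,.$$
Since $K_{X''}$ is pseudo-effective, so is $K_{B''}+\Delta$. As $\dim B''\leq3$, the pair $(B'',\Delta)$ has a good minimal model \cite{KMM,KM}. By (N4), the pull-back of $K_{B''}+\Delta$ to a suitable resolution $\widetilde B$ of $B''$ has a positive part $P_\sigma$ which is a semiample $\bbQ$-divisor.

Let $\widetilde X$ be a projective resolution of $X''$ which maps to $\widetilde B$. Since $X''$ is terminal, (N3) and (N4) show that $P_\sigma(K_{\widetilde X})$ is a semiample $\bbQ$-divisor. By Proposition \ref{prop:descent}, the variety $\widetilde X$ has a good minimal model, and hence so does $X$. This proves $G(X)$. Finally, $G(Y)$ follows from Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{Ambro} F.~Ambro, {\em The moduli b-divisor of an lc-trivial fibration}. Compos. Math. {\bf 141} (2005), 385--403.

\bibitem{BH} C.~Birkar and Z.~Hu, {\em Polarized pairs, log minimal models, and Zariski decompositions}. Nagoya Math. J. {\bf 215} (2014), 203--224.

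\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, {\em The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}. J. Algebraic Geom. {\bf 22} (2013), 201--248.

\bibitem{Campana} F.~Campana, {\em Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}. Invent. Math. {\bf 63} (1981), 187--223.

\bibitem{CL} F.~Caucci and L.~Lombardi, {\em Irregular fibrations of derived equivalent varieties}. arXiv:2207.14081.

\bibitem{Fujita} T.~Fujita, {\em Semipositive line bundles}. J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 30} (1983), 353--378.

\bibitem{GL} Y.~Gongyo and B.~Lehmann, {\em Reduction maps and minimal model theory}. Compos. Math. {\bf 149} (2013), 295--308.

\bibitem{HX} C.~Hacon and C.~Xu, {\em Existence of log canonical closures}. Invent. Math. {\bf 192} (2013), 161--195.

\bibitem{Huybrechts} D.~Huybrechts, {\em Fourier--Mukai transforms in algebraic geometry}. Oxford University Press, 2006.

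\bibitem{Kawamata} Y.~Kawamata, {\em $D$-equivalence and $K$-equivalence}. J. Differential Geom. {\bf 61} (2002), 147--171.

\bibitem{KMM} S.~Keel, K.~Matsuki and J.~McKernan, {\em Log abundance theorem for threefolds}. Duke Math. J. {\bf 75} (1994), 99--119; corrections, ibid. {\bf 122} (2004), 625--630.

\bibitem{Kollar} J.~Koll\'ar, {\em Rational curves on algebraic varieties}. Springer, 1996.

\bibitem{KM} J.~Koll\'ar and S.~Mori, {\em Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem{LO} M.~Lieblich and M.~Olsson, {\em Derived equivalences over base schemes and support of complexes}. arXiv:2208.14378.

\bibitem{Nakayama} N.~Nakayama, {\em Zariski-decomposition and abundance}. MSJ Memoirs {\bf 14}, Mathematical Society of Japan, 2004.

\bibitem{Orlov} D.~Orlov, {\em Equivalences of derived categories and $K3$ surfaces}. J. Math. Sci. {\bf 84} (1997), 1361--1381.

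\bibitem{Orlov-survey} D.~Orlov, {\em Derived categories of coherent sheaves and equivalences between them}. Russian Math. Surveys {\bf 58} (2003), 511--591.

\bibitem{Toda} Y.~Toda, {\em Fourier--Mukai transforms and canonical divisors}. Compos. Math. {\bf 142} (2006), 962--982.

\bibitem{Uehara-example} H.~Uehara, {\em An example of Fourier--Mukai partners of minimal elliptic surfaces}. Math. Res. Lett. {\bf 11} (2004), 371--375.

\bibitem{Uehara} H.~Uehara, {\em A trichotomy for the autoequivalence groups on smooth projective surfaces}. arXiv:1704.00292.

\end{thebibliography}

\end{document}
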